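\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathbb O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\ff}{\mathbf f}
\newcommand{\cell}{\mathrm{cell}}
\newcommand{\add}{\mathrm{add}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
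\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Sym}{Sym}

\title{A categorification of quantum groups of all types\\ at prime power roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We categorify the idempotented divided power form of every quantum group of finite type, including types $B$, $C$, $F$ and $G$, at every root of unity of prime power order. With finite cell modules in place of compact modules, the result holds for all symmetrizable Kac--Moody algebras.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Motivation}

Elias and Qi \cite[Theorem 6.2]{EQ2} put a $p$-differential on the thick calculus of \cite{KLMS}. They proved that the Grothendieck group of its compact derived category is the Beilinson--Lusztig--MacPherson form of quantum $\mathfrak{sl}_2$, with $q^2$ a primitive $p$th root of unity. Our aim is to replace $\mathfrak{sl}_2$ by an arbitrary simple Lie algebra, and $p$ by any of its powers.

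The program goes back to Khovanov \cite{Kh}. In higher rank, Khovanov and Qi \cite{KQ} found differentials on simply laced quiver Hecke algebras which respect the Serre relations, and Stephens \cite{St} treated the positive half of $\mathfrak{sl}_3$. Grlj and Lauda \cite{GL} made the positive Witt algebra act on simply laced Kac--Moody $2$-categories. Divided powers of the differential appear in \cite{EQ3}.

There is a reason why these constructions are simply laced. The differential is the vector field $x^2\,d/dx$, whose flow is $x\mapsto x/(1-tx)$. Dots of different root lengths are tied together by a polynomial such as $x^d-y$, and the flow does not respect this relation. We deal with the two parts of a root length separately. A power $d$ of $p$ is absorbed by the Frobenius map, since in characteristic $p$ we may let $y$ flow for time $t^d$. The part prime to $p$ is absorbed by folding, following Lusztig \cite{Lu} and McNamara \cite{Mc}.

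\subsection{A brief summary}

Fix a Cartan datum $(J,\cdot)$, a prime power $\ell=p^r>1$, and an algebraically closed field $\kk$ of characteristic $p$. Let $\Gamma$ be the cyclic group whose order is the prime-to-$p$ part of the least common multiple of the numbers $\bj\cdot\bj/2$, $\bj\in J$. Let $\omega$ be a complex root of unity of order $|\Gamma|$, and put
\[
\OO=\Z[\omega][q]/(\Phi_\ell(q^2)),
\]
where $\Phi_\ell$ is the cyclotomic polynomial. We construct a thick $2$-category $\cU$ with commuting actions of $\Gamma$ and of the additive group. Theorem \ref{main} says the following.
\begin{itemize}
\item For every Cartan datum, the finite cell modules over $\cU$ categorify Lusztig's idempotented divided power form $\dot U_\OO$.
\item In finite type every compact module is a finite cell module, so the compact derived category categorifies $\dot U_\OO$.
\end{itemize}
As usual in folding, Grothendieck groups are taken modulo classes induced from proper subgroups of $\Gamma$. They are ordinary Grothendieck groups when $\Gamma$ is trivial. This covers all symmetric types, types $B,C,F$ for $p=2$, and $G_2$ for $p=3$. For $\mathfrak{sl}_2$ and $r=1$ we recover the theorem of Elias and Qi.

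Chapter \ref{sec-sym} treats symmetric polynomials, and Chapter \ref{sec-K} develops tools for computing Grothendieck groups. Chapter \ref{sec-thick} constructs $\cU$. In Chapter \ref{sec-rel} we lift the relations of the quantum group; for the commutation of $E^{(a)}$ with $F^{(b)}$ we use the computation in \cite{EQ2}. Chapter \ref{sec-main} proves the main theorem. It ends with Proposition \ref{nogo}, which shows that the restriction to prime powers and the use of folding are both forced, if a cocommutative Hopf algebra is to make powers of the generators acyclic.

\subsection{Cell modules and compact modules}

A compact module is a direct summand of a finite cell module, and a summand may contribute a new class to the Grothendieck group. Elias and Qi approach this issue through the positivity of the grading. In higher rank and characteristic $p$, positivity is not available. We instead cut the category into pieces, using the triangular structure of \cite{KL3,Br2} and the standard modules of \cite{BKM}. These filtrations are compatible with derived categories because the group action twists only one of the two strands of a crossing (Lemma \ref{mackey}). The argument needs a finite root system. We do not know whether every compact module is a finite cell module in infinite type.

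\section{The additive group and symmetric polynomials}\label{sec-sym}

All modules are graded. Subcategories are understood to be closed under grading shifts, which we often omit.

\subsection{The Hopf algebra}

Let $H$ be the dual of $\kk[t]/(t^\ell)$, where $t$ is primitive of degree $-2$. We record an action of $H$ by the operator $g=\sum_n t^n\partial^{(n)}$. As an algebra,
\[
H=\kk[\partial_0,\dots,\partial_{r-1}]/(\partial_0^p,\dots,\partial_{r-1}^p),\qquad \partial_s=\partial^{(p^s)}.
\]
Put $\delta=\partial_{r-1}$, and call an $H$-module \emph{$\delta$-free} if it is free over $\kk[\delta]/(\delta^p)$. The quotient Hopf algebra $W=H/(\partial_0,\dots,\partial_{r-2})$ has graded dimension $\Phi_\ell(q^2)$. Let $\xi\in\Ext^2_H(\kk,\kk)$ be the class of $0\to\kk\to W\to W\to\kk\to0$. Its internal degree is $-2\ell$.

\begin{lemma}\label{free}
\begin{enumerate}
\item[(i)] A tensor product of two $H$-modules is $\delta$-free if and only if one factor is.
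\item[(ii)] If $M$ is bounded below and $\delta$-free, then $\Ext^*_H(\kk,M)[\xi^{-1}]=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is \cite[Theorem 1.10]{BIKP}, applied to the $\pi$-point $\delta$. For (ii), let $H'$ be generated by $\partial_0,\dots,\partial_{r-2}$. Then $\Ext^n_H(\kk,M)=\Ext^n_{H'}(\kk,\ker\delta)$. The $n$th term of the minimal resolution of $\kk$ over $H'$ is generated in degrees at most $n\ell/p$. So this group lives in degrees at least $c-n\ell/p$, for a constant $c$. Multiplication by $\xi$ raises $n$ by $2$ and lowers the degree by $2\ell$, so it is locally nilpotent.
\end{proof}

\subsection{Symmetric polynomials}

Let $\deg x_k=2$, $u_k=1-tx_k$ and $g(x_k)=x_k/u_k$. This action preserves the ring $\Sym_n$ of symmetric polynomials. Let $V_{a,b}\subset\Sym_a$ consist of the polynomials of degree at most $b$ in each variable. It is an $H$-module under
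\[
f\longmapsto g(f)\,(u_1\cdots u_a)^b .
\]
Its Schur polynomials form a basis of $\Sym_a\otimes\Sym_b$ over $\Sym_{a+b}$. The following is \cite[Proposition 2.16(i)]{EQ2} when $r=1$.

\begin{prop}\label{formal}
$H$ acts trivially on $P_n=\kk[e_\ell^\ell,e_{2\ell}^\ell,\dots]\subset\Sym_n$, and $\Sym_n/P_n$ is $\delta$-free.
\end{prop}

\begin{proof}
All $\ell$th powers are invariant. Put $S_n(a)=e_n^a\Sym_n$. Since $g(e_n)=e_n/(u_1\cdots u_n)$, there are exact sequences of $H$-modules
\begin{equation}\label{ses}
0\to S_n(a+1)\to S_n(a)\to S_{n-1}(a)\to0 .
\end{equation}
The basis above gives an isomorphism of $H$-modules $V_{n-1,1}\otimes S_n(1)\cong\Sym_{n-1}\otimes\, x_n\kk[x_n]$. The right side is free over $H$, because $g(x)=\sum t^kx^{k+1}$ and $x^\ell$ is invariant. If $\ell\nmid n$, the graded dimension of $V_{n-1,1}$ is not divisible by $\Phi_\ell(q^2)$, so $S_n(1)$ is $\delta$-free by Lemma \ref{free}. Induction using \eqref{ses} shows that $S_n(a)$ is $\delta$-free for $1\le a\le (n\bmod\ell)$.

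Now induct on $n$. If $\ell\nmid n$, the map $\Sym_n\to\Sym_{n-1}$ has $\delta$-free kernel and identifies $P_n$ with $P_{n-1}$. If $\ell\mid n$, the kernel of $\Sym_n/(e_n^\ell)\to\Sym_{n-1}$ is filtered by the $S_{n-1}(a)$ with $0<a<\ell$, so it is $\delta$-free. Hence $P_{n-1}\to\Sym_n/(e_n^\ell)$ has $\delta$-free cokernel. Filtering by powers of $e_n^\ell$ finishes the proof.
\end{proof}

\begin{defn}
A commutative algebra $S$ with commuting actions of $H$ and of a subgroup of $\Gamma$ is \emph{admissible} if it has a polynomial subalgebra $P$ such that $S/P$ is $\delta$-free, and the generators of $P$ have positive degree, are $H$-invariant, and are permuted by the group.
\end{defn}

Tensor products of admissible algebras are admissible. The ring $\Sym_n$ is admissible, and so is its degreewise limit $\Sym_\infty$. The same holds if $\deg x_k=2d$ and $u_k=1-t^dx_k$ for a power $d$ of $p$. Indeed, $H$ then acts through the analogous Hopf algebra for $\ell/d$ if $d<\ell$, and trivially otherwise. A tensor product of such rings is still admissible when the group permutes the factors.

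\section{Grothendieck groups and cell modules}\label{sec-K}

\subsection{Derived categories}

An \emph{$H$-category} will mean a graded $\kk$-linear category $\cC$, with morphism spaces bounded below and finite dimensional in each degree, together with a homogeneous functor $g=g_t\colon\cC\to\cC[[t]]$. We require that $g$ fixes objects, $g_0=1$, and $g_sg_t=g_{s+t}$. Reduction modulo $t^\ell$ gives an action of $H$. Modules are right modules with a compatible action of $H$, and we write $X$ for the module $\Hom(-,X)$. An \emph{equivariant object} is a module which is finitely generated and projective after forgetting $H$.

We recall from \cite{Qi} that inverting the maps whose cones are free over $H$ gives a triangulated category $\cD_H(\cC)$. Short exact sequences give triangles. The representable modules are compact generators, and morphisms from $X$ to shifts of $M$ form the Tate cohomology of $M(X)$. The compact objects form the thick subcategory generated by the representables in the homotopy category of equivariant objects. (That homotopy category is idempotent complete, since degree zero endomorphism rings are finite dimensional.) Write $\Loc$ for the localizing subcategory generated by a class of objects, and put
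\[
\cD(\cC)=\cD_H(\cC)/\Loc(W\otimes X: X\in\cC).
\]
For $r=1$ nothing is killed, and this is the $p$-DG derived category. Quotients of this kind are used in \cite{LQ} to reach cyclotomic rings. The cone of $\xi$ is built from $W$, and $\xi$ acts by zero on $W$. So the quotient simply inverts $\xi$:
\begin{equation}\label{hom}
\Hom^*_{\cD(\cC)}(X,M)=\Ext^*_H(\kk,M(X))[\xi^{-1}].
\end{equation}

We use two general theorems. By Neeman \cite{Ne}, the compact objects in a quotient by a compactly generated subcategory form the idempotent completion of the corresponding quotient of compact objects. By Thomason \cite{Th}, the Grothendieck group of a dense triangulated subcategory injects into that of the whole category, and the two categories are equal if this injection is onto.

\subsection{Folding}

Let $\Gamma'\subset\Gamma$ act on $\cC$, commuting with $g$. Write $\cD^c(\cC,\Gamma')$ for the compact objects of $\cD(\cC\rtimes\Gamma')$. A \emph{cell} is a module $\Ind_{\Gamma''}^{\Gamma'}(\chi\otimes X)$, where the object $X$ is fixed by $\Gamma''\subset\Gamma'$ and $\chi$ is a character of $\Gamma''$. The cells generate a dense triangulated subcategory $\cD^\cell(\cC,\Gamma')$, whose objects are the \emph{finite cell modules}. These subcategories are preserved by induction, by restriction, and by tensoring with finite dimensional representations.

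\begin{defn}
If $\Gamma$ acts on $\cC$, put
\[
K(\cC)=K_0(\cD^c(\cC,\Gamma))\Big/\sum_{\Gamma'\ne\Gamma}\Ind K_0(\cD^c(\cC,\Gamma')).
\]
Define $K^\cell(\cC)$ in the same way from finite cell modules. Define $K^\add(\cC)$ in the same way from finitely generated projective modules, with no action of $H$.
\end{defn}

The representation ring of $\Gamma$ modulo induced representations is $\Z[\omega]$. Hence $K^\cell(\cC)$ is an $\OO$-module spanned by the $\Gamma$-fixed objects. The group $K^\add(\cC)$ is free over $\Z[\omega][q^{\pm1}]$ on the $\Gamma$-fixed classes of indecomposable projective $\cC$-modules, taken up to shift.

We will compute classes by the following rule. If the associated graded of a module is a direct sum whose summands are permuted by $\Gamma$, then only the fixed summands contribute. For instance, if $\Gamma$ permutes the factors of $V^{\otimes n}$ transitively, then $V^{\otimes n}$ contributes the graded dimension of $V$ evaluated at $q^n$.

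\begin{lemma}\label{forget}
Forgetting the action of $H$ defines a map $K^\cell(\cC)\to K^\add(\cC)/(\Phi_\ell(q^2))$.
\end{lemma}

\begin{proof}
First, every simple $\cC\rtimes\Gamma$-module $L$ admits an action of $H$. Indeed, $g_1$ is an automorphism of the degreewise completed category, so it preserves the radical, and so do its homogeneous components. Choose $X$ with $L(X)\ne0$. The connected solvable group $\mathbb G_a\rtimes\mathbb G_m$ acts on $X/\mathrm{rad}$, and hence on the projective space of its submodules isomorphic to $L$ as ungraded modules. Borel's theorem gives a fixed point, as required.

For an equivariant object $M$, the multiplicity of the projective cover of $L$ is read off from the graded dimension of $\Hom(M,L)$. If $M$ is contractible, or lies in the thick subcategory generated by the $W\otimes X$, this $H$-module is $\delta$-free. Its graded dimension is then divisible by $\Phi_\ell(q^2)$. So the class of $M$ is additive on the Verdier quotient, which contains $\cD^\cell$. Induced objects go to induced classes.
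\end{proof}

\subsection{Excision}

\begin{defn}
An $H$-category $\cC$ with an action of a subgroup of $\Gamma$ is \emph{good} if
\[
\cD^\cell(S\otimes\cC,\Gamma')=\cD^c(S\otimes\cC,\Gamma')
\]
for every subgroup $\Gamma'$ of the acting group and every admissible $\Gamma'$-algebra $S$.
\end{defn}

By Thomason's theorem, it is equivalent to ask that cells generate $K_0(\cD^c)$. A direct sum of categories permuted by the group is good if each summand is good for its stabilizer.

\begin{lemma}\label{excision}
Let $\cC_0\subset\cC$ be a full subcategory stable under the group, and let $\cI$ be the ideal it generates. Suppose that $\cI(-,Y)\in\Loc(\cC_0)$ in $\cD_H(\cC)$ for every $Y$. If $\cC_0$ and $\cC/\cI$ are good, so is $\cC$.
\end{lemma}

\begin{proof}
The hypothesis on $\cI$ survives tensoring with another category, inducing to $\cC\rtimes\Gamma'$, and passing to $\cD$. We therefore suppress $S$ and $\Gamma'$. In the triangle $\cI(-,Y)\to Y\to\bar Y$, the first term lies in $\Loc(\cC_0)$ and the last is right orthogonal to it. So morphisms from $X$ to $Y$ modulo $\Loc(\cC_0)$ are given by $\Hom^*(X,\bar Y)$. By \eqref{hom}, these are the morphisms in $\cD(\cC/\cI)$. Thus $\cD^c(\cC)/\cD^c(\cC_0)$ is a dense subcategory of $\cD^c(\cC/\cI)$, and
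\[
K_0\cD^c(\cC_0)\to K_0\cD^c(\cC)\to K_0\cD^c(\cC/\cI)
\]
is exact. The outer groups are generated by cells, and every cell of $\cC/\cI$ lifts.
\end{proof}

\subsection{The basic example}

\begin{prop}\label{point}
Every admissible algebra is good.
\end{prop}

\begin{proof}
It suffices to show $\cD^\cell(S,\Gamma')=\cD^c(S,\Gamma')$ for $S$ admissible. By Lemma \ref{free} and \eqref{hom}, we may replace $S$ by $P$. A finite cell module with an idempotent endomorphism is defined over finitely many generators, so we may assume that $P$ is finitely generated. Modules are now modules over the complete intersection $R=P\otimes H$. We pass to a generic hypersurface, as in \cite{BW}:
\[
T=P[\partial_0,\dots,\partial_{r-1},y_0,\dots,y_{r-2}]\Big/\Big(\sum_{s=0}^{r-1} y_s\partial_s^p\Big),\qquad y_{r-1}=1,\quad \deg y_s=2\ell-2p^{s+1}.
\]
This ring is positively graded. So its graded $\Gamma'$-equivariant singularity category $\cD_{sg}(T)$, which is the stable category of maximal Cohen--Macaulay modules, is Krull--Schmidt and idempotent complete. We show that it is equivalent to $\cD^\cell(P,\Gamma')$.

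Send $M$ to $M[y]$, regarded as a $T$-module. This kills $R$ and $W\otimes P$, whose images are quotients of $T$ by regular sequences. The Tate resolution of $P$ over $R$ has exterior variables $\epsilon_s$ and divided power variables $\tau_s$, with $d\epsilon_s=\partial_s$ and $d\tau_s=\partial_s^{p-1}\epsilon_s$. That of $P[y]$ over $T$ has the same $\epsilon_s$ and one variable $\tau$. The comparison map is $\tau\mapsto\sum y_s\tau_s$. The induced map on $\Ext$ groups is therefore
\[
P\otimes\textstyle\bigwedge(\epsilon^*)\otimes\kk[\xi_0,\dots,\xi_{r-1}]\to P[y]\otimes\bigwedge(\epsilon^*)\otimes\kk[\xi'],\qquad \xi_s\mapsto y_s\xi',
\]
where $\xi_{r-1}=\xi$. It becomes bijective after inverting $\xi$ and $\xi'$, and inverting $\xi'$ computes morphisms in $\cD_{sg}(T)$. So the functor is fully faithful on $\cD^\cell$.

By the syzygy theorem, its image contains all finitely generated $P[y]$-modules, and hence all those supported where the $\partial_s$ vanish. Away from this locus $T$ is regular. So every object is a summand of its tensor product with a Koszul complex on high powers of the $\partial_s$, and the image is dense.

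Finally, for $s\le r-2$ the ring $T/(\partial_0,\dots,\partial_{s-1})$ becomes a localized polynomial ring once $\partial_s$ is inverted. By localization and d\'evissage, the Grothendieck group of $T$-modules is generated by these rings and by $P[y]$, up to shifts and characters. The former vanish in $\cD_{sg}(T)$. By Thomason's theorem the functor is essentially surjective.
\end{proof}

\section{Equivariant thick calculus}\label{sec-thick}

\subsection{Generators and relations}

Write $\bj\cdot\bj/2=d_\bj n_\bj$, with $d_\bj$ a power of $p$ and $p\nmid n_\bj$. Let $\Gamma$ act on $I=\bigsqcup_{\bj\in J}\Z/n_\bj$ by translation, and identify $J$ with the set of orbits. For $i\in\bi$ put $d_i=d_\bi$ and $i\cdot i=2d_i$. For $i\in\bi$ and $j\in\bj\ne\bi$, put $i\cdot j=\bi\cdot\bj/\mathrm{lcm}(n_\bi,n_\bj)$ if $i\equiv j$ modulo $\gcd(n_\bi,n_\bj)$. All other products are zero. This is a Cartan datum, with matrix $a_{ij}=i\cdot j/d_i$, and summing over orbits returns $(J,\cdot)$. If $J$ has finite type, so does $I$.

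In finite type we use the weight lattice of $I$. Otherwise we use the lattice freely generated by the fundamental weights $\varpi_i$ and simple roots $\alpha_i$. Write $\lambda_i=\langle h_i,\lambda\rangle$. The $\Gamma$-fixed weights form a root datum for $J$, with $\alpha_\bj=\sum_{j\in\bj}\alpha_j$. Let $\ff$ and $\dot U$ be Lusztig's integral forms over $\Z[q^{\pm1}]$ for this root datum, and put $q_\bj=q^{\bj\cdot\bj/2}$.

Order $J$, and write $i<j$ if the orbits are so ordered. Put
\[
Q_{ij}(x,y)=Q_{ji}(y,x)=(x^{1/d_i}-y^{1/d_j})^{-i\cdot j}\qquad(i<j),
\]
and $Q_{ij}=1$ for distinct $i,j$ in one orbit. These are polynomials, because $d_i$ and $d_j$ are powers of $p$ dividing $i\cdot j$.

We use the Kac--Moody $2$-category with these parameters, in Rouquier's presentation \cite{Ro1,Br1} with all diagrams reflected in a horizontal axis. It is generated by dots $x$ on $\cE_i$, crossings $\psi_{ij}\colon\cE_i\cE_j\to\cE_j\cE_i$, and adjunction maps $\eta\colon1_\lambda\to\cE_i\cF_i1_\lambda$ and $\varepsilon\colon\cF_i\cE_i1_\lambda\to1_\lambda$. One imposes the quiver Hecke and adjunction relations, and inverts certain matrices of $2$-morphisms. Among these are the sideways crossings $\cF_i\cE_j\to\cE_j\cF_i$ for $i\ne j$. By \cite{Br1}, this presentation is equivalent to that of \cite{KL3}.

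\subsection{The action}

On a strand of colour $i$ put $u=1-t^{d_i}x$. Numerical subscripts indicate the position of a strand.

\begin{prop}
The following formulas define an action of the formal additive group:
\begin{equation}\label{action}
\begin{gathered}
g(x)=x/u,\qquad g(\psi_{ii})=u_1\psi_{ii}u_2,\qquad g(\psi_{ij})=\psi_{ij}u_2^{a_{ji}}\quad(i\ne j),\\
g(\eta)=u^{\lambda_i-1}\eta,\qquad g(\varepsilon)=\varepsilon u^{-\lambda_i-1}.
\end{gathered}
\end{equation}
It commutes with $\Gamma$, and fixes the sideways crossings for $i\neq j$.
\end{prop}

\begin{proof}
We have $g(Q_{ij}(x,y))=Q_{ij}(x,y)\,u(x)^{a_{ij}}u(y)^{a_{ji}}$. In the faithful polynomial representation, $\psi_{ii}$ is the divided difference, while $\psi_{ij}$ exchanges the variables and, if $i>j$, multiplies by $Q_{ij}$. On the summand for the word $i_1\cdots i_n$, consider the operator
\[
f\longmapsto g(f)\prod_{k<l}u_k^{c(i_k,i_l)},
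\]
where $c(i,i)=1$, $c(i,j)=a_{ij}$ for $i>j$, and $c(i,j)=0$ otherwise. Conjugation by it gives the first line of \eqref{action}. So the quiver Hecke relations are preserved. In the adjunction relations the two powers of $u$ cancel. The matrices to be inverted are unchanged modulo $t$, so they remain invertible. The group law follows from $u_{s+t}(x)=u_s(x)u_t(g_sx)$.

In the sideways crossing with rightmost weight $\lambda$, the cup, crossing and cap contribute the exponents $\lambda_i-1$, $a_{ij}$ and $1-\lambda_i-a_{ij}$ on the strand $i$. Their sum is zero.
\end{proof}

In \eqref{action}, only the strand running from lower right to upper left of a crossing is twisted. For an upward diagram $f\colon Z\to Z'$, the mate $f^*$ satisfies $g(f^*)=(\kappa_{Z'}^{-1}g(f)\kappa_Z)^*$. Here $\kappa_Z$ is the product over the strands of $u^{\mu_i+1}$, where $i$ is the colour of the strand and $\mu$ is the weight to its right. On a crossing, this conjugation moves the twist to the other strand. Reflection in a horizontal axis does the same. Hence reflecting and then taking the mate defines an equivariant \emph{mirror} functor from upward to downward diagrams, which reverses horizontal composition.

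\subsection{Divided powers}

The divided power $\cE_i^{(a)}$ is the image of the idempotent $\mathsf e=x_1^{a-1}\cdots x_{a-1}\psi_{w_0}$, with the usual grading shift. The polynomial representation gives
\[
g(\psi_{w_0})=\prod_k u_k^{a-k}\cdot\psi_{w_0}\cdot\prod_k u_k^{k-1},\qquad\text{so}\qquad g(\mathsf e)=\mathsf e\prod_k u_k^{k-1}.
\]
Thus $\mathsf e\Hom(-,\cE_i^a)$ is stable under $g$, and the action extends to $\cE_i^{(a)}$. It multiplies the complete merge by $\prod u_k^{k-1}$ and the complete split by $\prod u_k^{a-k}$. For the split $\mathsf s\colon\cE^{(a+b)}\to\cE^{(a)}\cE^{(b)}$ and the opposite merge $\mathsf m$, it follows that
\begin{equation}\label{split}
g(\mathsf s)=(u_1\cdots u_a)^b\,\mathsf s,\qquad g(\mathsf m)=\mathsf m\,(u_{a+1}\cdots u_{a+b})^a .
\end{equation}
Define $\cF_i^{(a)}$ as the mirror image.

Crossings of distinct colours in one orbit are invariant natural isomorphisms satisfying the relations of the symmetric group. So the \emph{layer} $\prod_{j\in\bj}\cE_j^{(a_j)}$ is canonically independent of the order of its factors, and likewise for $\cF$. We write $\cE_\bj^{(a)}$ and $\cF_\bj^{(a)}$ when all exponents equal $a$. A \emph{monomial} is a sequence of layers, and a \emph{word} is a product of thin strands.

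\begin{defn}
Let $\cU$ be the $2$-category of monomials, and $\cA=\bigoplus_\nu\cA(\nu)$ the quiver Hecke category of upward monomials. We write $K(\cU)=\bigoplus K(\cU(\lambda,\mu))$, summed over $\Gamma$-fixed weights. The same convention applies to $K^\cell$, to $K^\add$, and to $\cA$.
\end{defn}

Horizontal composition of equivariant objects is exact and commutes with tensoring by $H$-modules. It therefore makes all these groups into rings.

For $\mathfrak{sl}_2$, our formulas are defined over $\Z$. Their linear terms give the differential $\partial$ of \cite[\S5]{EQ2}, and $g=\exp(t\partial)$ over $\Q$. The morphism spaces are free over $\Z$ \cite{KLMS}, so identities for $\partial$ which hold modulo every prime hold integrally and can be exponentiated. They then apply to each colour $i$, with $t^{d_i}$ in place of $t$. In particular, by \cite[Corollary 4.8]{EQ1}, the bubbles of colour $i$ transform as the ring $\Sym_\infty$.

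\subsection{The underlying additive category}

We need three facts which do not involve $H$. Call a monomial \emph{ordered} if it has the form $X^+X^-1_\lambda$, with $X^+$ upward and $X^-$ downward. Its \emph{level} is the total thickness of $X^+$. Let $\cU_m\subset\cU(\lambda,\mu)$ be the full subcategory of ordered monomials of level at most $m$, and $\cI_m$ the ideal it generates.

\medskip\noindent\textbf{(F1)} The ring $\Pi=\End(1_\lambda)$ is $\bigotimes_{i\in I}\Sym_\infty$. Morphism spaces between words are free over $\Pi$, with a basis of reduced dotted diagrams. Webster \cite[Theorem A]{We} proves this when the $d_i$ are invertible. To apply it here, lift the $Q_{ij}$ to $\Z$ with extreme coefficients $\pm1$. The spanning argument of \cite[\S3.2]{KL3} works over $\Z$, independence over $\Z$ follows from independence over $\Q$, and we may then change scalars to $\kk$.

Between ordered words, choose the diagrams with caps at the bottom and cups at the top. Those with at most $m$ upward through strands span $\cI_m$, by induction on $m$; this is a triangular basis in the sense of \cite{Br2}. In particular
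\begin{equation}\label{cartan}
\cU_m/\cI_{m-1}\simeq\bigoplus_{\mathrm{ht}\,\alpha=m}\cA(\alpha)\otimes\cA(\alpha+\lambda-\mu)\otimes\Pi .
\end{equation}

\noindent\textbf{(F2)} For $\Lambda$ dominant, let $\cV(\Lambda)$ be the quotient of $\bigoplus_\mu\cU(-\Lambda,\mu)$ by the ideal generated by all $X\cF_i1_{-\Lambda}$, and let $v$ be the image of $1_{-\Lambda}$. Its split Grothendieck group, after idempotent completion, is the integral form of the integrable module of lowest weight $-\Lambda$ for the datum $I$. Moreover $\End(v)$ is the quotient $\bigotimes_i\Sym_{\Lambda_i}$ of $\Pi$. See \cite{KK}, \cite[\S4]{Ro2} and \cite[\S4]{BD}.

\medskip\noindent\textbf{(F3)} For each simple $\cA$-module $L$ there is a monomial $X_L$, depending $\Gamma$-equivariantly on $L$, such that the matrix of multiplicities of indecomposable projectives in the $X_L$ is unitriangular up to shifts. This is the argument of \cite[\S3.2]{KL1}, run one orbit at a time. Go through the orbits periodically. For the first orbit $\bj$ and $j\in\bj$, let $a_j$ be the largest number of letters $j$ beginning a word on which $L$ is nonzero. These colours commute. By loc.\ cit., $L(\prod\cE_j^{(a_j)}\,\cdot\,)$ is a simple module, which together with $(a_j)$ determines $L$. Continue with this module, and let $X_L$ be the resulting sequence of layers. Then $\dim L(X_L)=1$. Any other simple module which is nonzero on $X_L$ has a lexicographically larger sequence.

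\subsection{A one-sided Mackey filtration}

\begin{lemma}\label{mackey}
Let $Y$ be an upward monomial.
\begin{enumerate}
\item[(i)] The module $\Res Y\colon(X',X'')\mapsto\cA(X'X'',Y)$ has a finite $H$-stable filtration with subquotients $Y'\boxtimes N$. Here $Y'$ is a monomial and $N$ is an equivariant object.
\item[(ii)] The left module $(X',X'')\mapsto\cA(Y,X'X'')$ has a finite $H$-stable filtration with subquotients $N'\boxtimes\cA(Y'',-)$. Here $Y''$ is a monomial and $N'$ is projective over $\cA$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a divided power this is \eqref{split}. For $Y=Y_1Y_2$, use the Mackey filtration \cite[Proposition 2.18]{KL1}. It is stable because $g$ only inserts dots. A subquotient is induced from $\Res Y_1\boxtimes\Res Y_2$ along the block crossing
\[
X_1'X_2'X_1''X_2''\to X_1'X_1''X_2'X_2''.
\]
The strands moving to the left are those of $X_1''$. Modulo diagrams with fewer crossings, $g$ multiplies the block crossing by the product, over these strands, of $u^{\langle h_i,\mathrm{wt}X_2'\rangle}$. This is a central element for the factor $X_1''$. So it changes the action of $H$ only in the second tensor factor, and (i) follows by induction. In (ii) the block crossing is upside down, so the twisted strands are those of $X_2'$.
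\end{proof}

\section{Lifting the relations}\label{sec-rel}

\subsection{Products and commutators}

\begin{prop}\label{rank1}
In both $K^\cell(\cU)$ and $K^\add(\cU)$, the classes of $\cE_\bj^{(a)}$ and $\cF_\bj^{(a)}$ satisfy the product formulas for divided powers and the commutation formulas \cite[23.1.3]{Lu}. Every monomial lies in the triangulated hull of the ordered monomials, inside the homotopy category of equivariant objects.
\end{prop}

\begin{proof}
By \eqref{split}, composing $\mathsf s$ with elements of $V_{a,b}$ gives an equivariant isomorphism
\begin{equation}\label{EE}
V_{a,b}\otimes\cE_i^{(a+b)}\cong\cE_i^{(a)}\cE_i^{(b)}.
\end{equation}
Its mirror image handles $\cF_i$. For $i\ne j$, sideways crossings give an equivariant isomorphism $\cF_i^{(b)}\cE_j^{(a)}\cong\cE_j^{(a)}\cF_i^{(b)}$.

Elias and Qi \cite[Proposition 6.3]{EQ2} prove that the Sto\v si\'c decomposition of $\cE^{(a)}\cF^{(b)}1_n$, for $n\ge b-a$, underlies a $\partial$-stable filtration. Its subquotients are the representable modules $\cF^{(b-k)}\cE^{(a-k)}1_n$, with the expected binomial multiplicities. They prove the symmetric statement for $n\le b-a$. The filtration is split over $\Z$, so exponentiating gives the same statements for $g$. Repeated use of these filtrations puts any monomial in order. The commutation formulas outside the stated ranges follow by inverting a unitriangular system.

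For an orbit $\bj$, take the product of these isomorphisms or filtrations over $j\in\bj$. The group $\Gamma$ permutes the subquotients. The fixed ones make the same choice for each $j$, so their degree shifts are multiplied by $n_\bj$. This replaces $q^{d_j}$ by $q_\bj$.
\end{proof}

\subsection{Higher Serre relations}

Let $\bi\ne\bj$ and $m\geq1$. Put $c=-m\langle h_\bi,\alpha_\bj\rangle$, and let $n=c+N$ with $N\ge1$. We express the higher Serre relations as the requirement that
\begin{equation}\label{SL}
\sum_{k=0}^n z^k\,\theta_\bi^{(k)}\theta_\bj^{(m)}\theta_\bi^{(n-k)}\quad\text{is divisible by}\quad\prod_{s=0}^{N-1}(1+q_\bi^{2s+1-N}z).
\end{equation}

\begin{prop}\label{serre}
The classes of the $\cE_\bj^{(a)}$ satisfy \eqref{SL} in $K^\cell(\cA)$ and in $K^\add(\cA)$.
\end{prop}

\begin{proof}
Put $Y=\cE_\bj^{(m)}$. First fix $i\in\bi$, and let $C=\bigoplus_kC_k$ with $C_k=\cE_i^{(k)}Y\cE_i^{(n-k)}$. Let $V=V_{1,N-1}$ be the space of polynomials of degree less than $N$. For $f\in V$, define $d_f\colon C_k\to C_{k+1}$ as follows: split a thin strand off the right factor, multiply it by $f$, move it across $Y$, and merge it with the left factor. Define $d_f^*$ by moving a strand the other way. For $N=1$ these are the maps in the usual Serre complex \cite{Ro1}.

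The split, crossing and merge in $d_f$ twist only the moving strand, with exponents $n-k-1$, $-c$ and $k$. Their sum is $N-1$, so $f\mapsto d_f$ is equivariant. The degree of $d_{x^s}$ is $d_i(2s+1-N)$.

In the polynomial representation, an element of $C_k$ is an $S_n$-equivariant function $\phi$ of a $k$-element subset $A\subset\{1,\dots,n\}$. After normalizing signs,
\[
(d_f\phi)(A)=\sum_{a\in A}\frac{(fQ_+)(x_a)\,\phi(A\setminus a)}{\prod_{b\in A\setminus a}(x_a-x_b)},\qquad
(d^*_h\phi)(A)=\sum_{a\notin A}\frac{(hQ_-)(x_a)\,\phi(A\cup a)}{\prod_{b\notin A\cup a}(x_a-x_b)}.
\]
Here $Q_\pm$ are the factors picked up in crossing $Y$. Their product has degree $c$ and leading coefficient $\pm1$. Antisymmetry of the denominators shows that $d_f^2=(d_h^*)^2=0$, and that the off-diagonal terms of the anticommutator cancel. What remains is
\[
d_fd_h^*+d_h^*d_f=\sum_{a=1}^n\frac{(fhQ_+Q_-)(x_a)}{\prod_{b\ne a}(x_a-x_b)}.
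\]
This element is central. For $f=x^s$ and $h=x^{s'}$, it is $0$ if $s+s'<N-1$ and $\pm1$ if $s+s'=N-1$. After a triangular change of the $d_h^*$, with central coefficients, we obtain an action of the split Clifford algebra of $V\oplus V^*$. That is a matrix algebra, so $C\cong\bigwedge V\otimes M$ for some projective $M$, ignoring $H$.

Now let $C$ be the sum of all $\prod_{i\in\bi}\cE_i^{(k_i)}\cdot Y\cdot\prod_{i\in\bi}\cE_i^{(n-k_i)}$. The operators for different $i$ commute, so $C$ is free in the same sense over $(\bigwedge V)^{\otimes\bi}$. Filter it by powers of the augmentation ideal. This filtration is stable under $H$ and $\Gamma$. Its associated graded is $(\bigwedge V)^{\otimes\bi}\otimes M$, where $M$ is now the top quotient. By induction on the multidegree $(k_i)$, each component of $M$ is a finite cell module for its stabilizer. Only constant multidegrees contribute to the class of a constant component of $C$. So the sum in \eqref{SL} equals the product in \eqref{SL} times $\sum_kz^k[M_{(k,\dots,k)}]$.
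\end{proof}

\subsection{There are no further relations}

Our Grothendieck groups might a priori have torsion, so we need an integral presentation of $\ff$. We deduce it from Kashiwara's description of Demazure modules \cite[\S3]{Ka}. In this section $i,j$ denote elements of $J$.

\begin{lemma}\label{present}
The $\Z[q^{\pm1}]$-algebra $\ff$ is presented by the $\theta_i^{(a)}$, the product formula for divided powers, and \eqref{SL}.
\end{lemma}

\begin{proof}
Let $\ff'$ be defined by the product formula alone; it is a lattice in the free algebra over $\Q(q)$. Let $T_{ij}\subset\ff'$ be spanned by the $\theta_i^{(a)}\theta_j^{(m)}\theta_i^{(b)}$, and let $S_{ij}\subset T_{ij}$ be spanned by the relations \eqref{SL}. For fixed $m$ and $n>c$, the quotient $T_{ij}/S_{ij}$ is free on the terms with $k\le c$. Hence $S_{ij}$ is saturated.

Write $\mathsf L,\mathsf R$ for left and right multiplication by $\theta_i$. By the $q$-binomial theorem, $S_{ij}\otimes\Q(q)$ is generated under $\mathsf L$ and $\mathsf R$ by the elements
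\[
y_m=\prod_{s=0}^c(\mathsf L-q_i^{2s-c}\mathsf R)\,\theta_j^m .
\]
These vanish in $\ff$ \cite[7.1.5]{Lu}. Lusztig's two skew derivations for $i$ kill $y_m$, as one sees by applying the factors in increasing or decreasing order. Those for $j$ lower $m$ and rescale $\mathsf L$ or $\mathsf R$ by $q_i^{a_{ij}}$, so they send $y_m$ into $\Q(q)[\mathsf L,\mathsf R]y_{m-1}$. When $E_k^{(a)}$ is moved past an element of $T_{ij}$, written in the $F$'s, the coefficients lie in $T_{ij}$. By saturation, the same is true of $S_{ij}$.

Let $\tilde\ff$ be the algebra with the stated presentation. We have shown that the Verma module operators $E_k^{(a)},F_k^{(a)}$ on $\ff'$ descend to $\tilde\ff$. For $\lambda$ dominant, they descend further to
\[
\tilde V=\tilde\ff\Big/\sum_{i,\ a>\lambda_i}\tilde\ff\theta_i^{(a)} .
\]
This surjects onto the integral form $V$ of the simple module of highest weight $\lambda$. It suffices to prove injectivity, since we can then take $\lambda$ large.

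By \eqref{SL}, each vector of $\tilde V$ is killed by $F_i^{(a)}$ for all large $a$. Consequently, if an $\mathfrak{sl}_2$-subquotient has weights at most $n$, then its weights are at least $-n$. Otherwise it would contain $y\ne0$ of weight $-e<-n$ killed by all $F_i^{(a)}$ with $a>0$, and then $y=F_i^{(e)}E_i^{(e)}y=0$.

Start with the highest weight line $D\subset\tilde V$, and repeatedly replace $D$ by $D'=\sum_aF_i^{(a)}D$. These subspaces are stable under all $E_k^{(a)}$, and they exhaust $\tilde V$. Suppose that $D$ injects into $V$; we show that $D'$ does.

By \cite{Ka}, the image of $D$ is spanned by canonical basis elements. It contains, from each $i$-string, either nothing, or the top element alone, or the whole string. The strings of highest weight at least $n$ span an $\mathfrak{sl}_2$-submodule $V_{\ge n}$. In $V_{\ge n}/V_{>n}$, the elements of a string are obtained from either end by divided powers. Let $D_{\ge n}$ be the preimage of $V_{\ge n}$ in $D$, and let $D'_{\ge n}$ be the $\mathfrak{sl}_2$-submodule it generates.

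The quotient $D'_{\ge n}/D'_{>n}$ has weights at most $n$, hence at least $-n$. So the bottom $y$ of a whole string satisfies $y=F_i^{(n)}E_i^{(n)}y$ there. The quotient is therefore spanned by the $F_i^{(a)}b$, where $0\le a\le n$ and $b$ runs over the tops of strings in $D$ of highest weight $n$. These vectors have independent images in $V_{\ge n}/V_{>n}$.
\end{proof}

\section{The categorification theorem}\label{sec-main}

\subsection{The main theorem}

\begin{thm}\label{main}
Let $(J,\cdot)$ be any Cartan datum, and let $\ell=p^r$.
\begin{enumerate}
\item[(i)] There is an isomorphism of $\OO$-algebras $\dot U_\OO\cong K^\cell(\cU)$ sending $E_\bj^{(a)}1_\lambda$ and $F_\bj^{(a)}1_\lambda$ to the classes of $\cE_\bj^{(a)}1_\lambda$ and $\cF_\bj^{(a)}1_\lambda$.
\item[(ii)] If $J$ has finite type, then every compact module is a finite cell module, and $\dot U_\OO\cong K(\cU)$.
\item[(iii)] If $\ell_\bj=\ell/\gcd(\ell,\bj\cdot\bj/2)>1$, then $\cE_\bj^{\ell_\bj}$ and $\cF_\bj^{\ell_\bj}$ are zero in the derived category.
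\end{enumerate}
\end{thm}

\begin{proof}
The algebra $\dot U$ is presented by two copies of $\ff$ and the commutation formulas \cite[31.1.3]{Lu}. So Chapter \ref{sec-rel} and the mirror functor give homomorphisms
\[
\gamma\colon\dot U_\OO\to K^\cell(\cU),\qquad \gamma^\add\colon\dot U[\omega]\to K^\add(\cU),\qquad \ff[\omega]\to K^\add(\cA).
\]
The first is onto, because the $\Gamma$-fixed monomials are products of the $\cE_\bj^{(a)}$ and $\cF_\bj^{(a)}$. The third is onto by (F3).

The third is also injective. For $\Lambda$ dominant and $\Gamma$-fixed, $[v]$ is a basis element of $K^\add(\cV(\Lambda))$, so it generates a nonzero lowest weight module over the fraction field. An element of the kernel kills $[v]$. It therefore kills the lowest weight vector of every simple integrable lowest weight module, and so is zero.

Now filter $K^\add(\cU)$ by level. By \eqref{cartan}, the associated graded of $\gamma^\add$ is an isomorphism between two copies of $(\ff\otimes\ff)[\omega]$ for each $\lambda$. So $\gamma^\add$ is an isomorphism. Its reduction modulo $\Phi_\ell(q^2)$ is the composite of $\gamma$ with the map of Lemma \ref{forget}. Hence $\gamma$ is injective, proving (i).

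Part (ii) follows from (i) and Proposition \ref{good} below. For (iii), let $j\in\bj$. The module $V_{1,\ell_\bj-1}$ is $\delta$-free, since $g(1)=u^{\ell_\bj-1}=\sum_{k<\ell_\bj}(t^{d_j}x)^k$. Now apply \eqref{EE}, Lemma \ref{free} and \eqref{hom}.
\end{proof}

For $\mathfrak{sl}_2$ the canonical basis consists of monomials. So Theorem \ref{main} also contains the statement about the canonical basis in \cite[Theorem 6.2]{EQ2}.

\begin{prop}\label{good}
In finite type, $\cU(\lambda,\mu)$ is good for all $\Gamma$-fixed $\lambda,\mu$.
\end{prop}

The next three sections prove this. Each reduces the problem to a smaller category.

\subsection{Removing cups and caps}

We deduce Proposition \ref{good} from the following statement.

\begin{prop}\label{half}
In finite type, let $\cC$ be good for a subgroup fixing $\nu$. Then $\cA(\nu)\otimes\cC$ is good.
\end{prop}

\begin{proof}[Proof of Proposition \ref{good}]
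By Proposition \ref{rank1}, every compact module comes from some $\cU_n$. The categories \eqref{cartan} are good, by Proposition \ref{point} and two applications of Proposition \ref{half}. By Lemma \ref{excision} and induction on $n$, it is enough to show that
\begin{equation}\label{cups}
(\cI_m/\cI_{m-1})(-,Y)\in\Loc(\cU_m)
\end{equation}
for all $m\le n$ and all $Y=Y^+Y^-$ in $\cU_n$. We induct on $m$. For $Z$ of level $m$, the induction hypothesis gives $\bar Z:=Z/\cI_{m-1}(-,Z)\in\Loc(\cU_m)$.

By (F1), the module in \eqref{cups} is obtained from its restriction to level $m$ by the additive functor $Z\mapsto\bar Z$. Also by (F1), its value on $Z^+Z^-$ of level $m$ is
\[
\Big(\Hom(Z^+T,Y^+)\otimes_{T\in\cA}\Hom(T^*Z^-,Y^-)\Big)\otimes\Pi .
\]
The two factors consist of upward and of downward diagrams, and they are joined by the nested cups $1\to TT^*$. We give $T^*$ the twisted action of $H$ for which these cups are invariant, so that the identification is equivariant.

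Apply Lemma \ref{mackey}(i) to the first factor and its mirror image to the second. All the twisting falls on $T$ and $T^*$. We obtain a finite filtration of the restriction to level $m$, with subquotients $M\otimes Z$, where $M$ is an $H$-module and $Z$ is representable. It splits after forgetting $H$. So the module in \eqref{cups} is filtered by modules $M\otimes\bar Z$. These lie in $\Loc(\cU_m)$, because $M$ has a finite filtration by sums of trivial modules.
\end{proof}

\subsection{Removing one orbit of roots}

For an orbit $\bj$, put $s_\bj=\prod_{j\in\bj}s_j$. Choose a reduced expression $s_{\bj_1}s_{\bj_2}\cdots$ for the longest element, and put $w_k=s_{\bj_1}\cdots s_{\bj_{k-1}}$. The positive roots of $I$ fall into \emph{blocks} $\{w_k\alpha_j:j\in\bj_k\}$. They are consecutive in the associated convex order. Let $\vartheta_k(\nu)$ be the sum of the coefficients in $w_k^{-1}\nu$ of the $\alpha_i$ with $i\notin\bj_k$. This linear form is $\Gamma$-invariant. It is negative on the blocks before $k$, zero on block $k$, and positive on the later blocks.

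We use the following results of \cite[\S\S2--3]{BKM}; see also \cite{KlL}. They ignore $H$. The simple $\cA$-modules $L(\pi)$ are indexed by multisets $\pi=(m_\beta)$ of positive roots. Each is the head of a standard module $\Delta(\pi)$, which is the induction product of modules $\Delta(\beta^{m_\beta})$ in decreasing order.
\begin{enumerate}
\item[(S1)] If $\Delta(\beta^m)$ is nonzero on a word, then the weight of any initial subword is a sum of roots $\preceq\beta$.
\item[(S2)] Every finitely generated projective module has a finite filtration by standard modules.
\item[(S3)] $\Ext^1(\Delta(\pi),\Delta(\pi))=0$ and $\End\Delta(\pi)\cong\bigotimes_\beta\Sym_{m_\beta}$, where the variables for $\beta$ have degree $\beta\cdot\beta$.
\end{enumerate}

Let $\cA_k$ be the quotient of $\cA$ by the words having an initial subword with $\vartheta_k>0$. By (S1), its simple modules are the $L(\pi)$ with $\pi$ supported in the first $k$ blocks. For the last block, $\cA_k=\cA$. Let $\cA_0$ be $\kk$, in weight zero. The next section proves the following.

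\begin{prop}\label{cusp}
Suppose $\vartheta_k(\nu')=0$ and $\cA_k(\nu')\ne0$. There is an object $X_0\in\cA_k(\nu')$, fixed by the stabilizer of $\nu'$, such that $\End(X_0)$ is admissible and every object lies in the thick subcategory generated by $X_0$ in the homotopy category.
\end{prop}

\begin{proof}[Proof of Proposition \ref{half}]
We show that $\cA_k(\nu)\otimes\cC$ is good, by induction on $k$. Write $\vartheta=\vartheta_k$. Let $\cQ_c$ be the quotient of $\cA_k(\nu)$ by the words having an initial subword with $\vartheta=0$ and length greater than $c$. Then $\cQ_c=\cA_k(\nu)$ for large $c$. Also $\cQ_0=\cA_{k-1}(\nu)$, since both are quotients by ideals generated by objects, and they have the same simple modules.

Fix $c\ge1$, and let $\nu'$ run over the weights of height $c$ with $\vartheta(\nu')=0$. Put
\[
\cB=\bigoplus_{\nu'}\cA_k(\nu')\otimes\cA_{k-1}(\nu-\nu').
\]
By Proposition \ref{cusp}, replacing $\cA_k(\nu')$ by the admissible algebra $\End(X_0)$ does not change the compact derived categories. So $\cB\otimes\cC$ is good, by induction on $k$. We will embed $\cB$ in $\cQ_c$, with quotient $\cQ_{c-1}$, and check the hypothesis of Lemma \ref{excision}. Induction on $c$ then finishes the proof. Below, $\Res$ and $\Ind$ refer to the pairs $(\nu',\nu-\nu')$, and $\bar Y$ is the image of $Y$ in $\cQ_c$.

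\emph{Restriction.} Suppose that a Mackey subquotient $Z'\boxtimes Z''$ of a word $Z_1Z_2$ survives in $\cB$. Then $Z_1$ is a shuffle of initial subwords of $Z'$ and $Z''$. The first has $\vartheta\le0$, and the second has $\vartheta<0$ unless it is empty. Therefore
\begin{equation}\label{shuffle}
\vartheta(Z_1)\le0,\quad\text{with equality only if $Z_1$ is an initial subword of $Z'$.}
\end{equation}
So the restriction of a word killed in $\cQ_c$ has zero image in $\cB$. Conversely, the definitions show that the restriction of a $\cQ_c$-module is a $\cB$-module. Hence $\Res\bar Y$ is the image of $\Res Y$ in $\cB$. If $Y=Y'Y''$ with $Y'$ of one of the weights $\nu'$, then by \eqref{shuffle} this image is $Y'\boxtimes Y''$. Thus concatenation embeds $\cB$ as a full subcategory of $\cQ_c$. Let $\cI$ be the ideal it generates. Then $\cQ_c/\cI=\cQ_{c-1}$.

\emph{The ideal.} We claim that the counit $\Ind\Res\bar Y\to\bar Y$, whose image is $\cI(-,Y)$, is injective. By (S1), each $\Delta(\pi)$ either is a $\cQ_c$-module, or is induced from a pair of weights on which $\cQ_c$ vanishes. In the first case $\mathrm{Tor}_1(\Delta(\pi),\cQ_c)=0$, because the defining ideal of $\cQ_c$ is idempotent. In the second case all the Tor groups vanish. So by (S2), $\bar Y$ is filtered by standard modules of the first kind.

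For such a module, write $\pi=\pi'+\pi''$, where $\pi'$ is the part in block $k$. If $\pi'$ has height less than $c$, then $\Res\Delta(\pi)=0$ by (S1). Otherwise (S1) and the Mackey filtration give $\Res\Delta(\pi)=\Delta(\pi')\boxtimes\Delta(\pi'')$, and the counit is an isomorphism. Since $\Ind$ and $\Res$ are exact, the claim follows.

\emph{The action of $H$.} By the claim and Lemma \ref{mackey}(i), $\cI(-,Y)$ has a finite $H$-stable filtration by modules $\Ind(Y'\boxtimes N)$. Here $Y'$ is representable over $\cA_k(\nu')$, and $N$ is a module over $\cA_{k-1}$. By Lemma \ref{mackey}(ii), each value of $\Ind(Y'\boxtimes N)$ is filtered by $H$-modules of the form $M\otimes N(X'')$. These are free if the values of $N$ are. So $\Ind(Y'\boxtimes-)$ descends to a triangulated functor $\cD_H(\cA_{k-1}(\nu-\nu'))\to\cD_H(\cQ_c)$. It preserves sums and sends representables into $\cB$. Its image therefore lies in $\Loc(\cB)$, and so does $\cI(-,Y)$.
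\end{proof}

\subsection{A single orbit of roots}

\begin{proof}[Proof of Proposition \ref{cusp}]
Put $w=w_k$ and $w'=ws_{\bj_k}$. The category $\cA_k(\nu')$ has just one simple module $L(\pi)$, where $\nu'=\sum_{j\in\bj_k}m_jw\alpha_j$ and $\pi=(m_j)$. As in the previous proof, its projective modules are filtered by $\Delta(\pi)$. By (S3) they are direct sums of copies of $\Delta(\pi)$. Take $X_0=X_{L(\pi)}$ from (F3). Its image is $\Delta(\pi)$ up to shift, so $B=\End(X_0)$ is a polynomial ring.

To understand the action of $H$, we realize this category in an extremal weight space. Let $\Lambda=\sum m_j\varpi_j$, so that $\nu'=w\Lambda-w'\Lambda$. In $\cV(\Lambda)$, the ring $B'=\End(v)$ is admissible. By (F2) and (S3), it has the same graded dimension as $B$. Our reduced expression gives monomials $\cE_w$ and $\cE_{w'}$ taking $v$ to the extremal weights $-w\Lambda$ and $-w'\Lambda$. By the Sto\v si\'c decomposition, each of their layers is an equivalence of the corresponding weight categories. Let $\cF_{w'}$ be the monomial inverse to $\cE_{w'}$. For $X\in\cA(\nu')$ define
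\[
\Psi(X)=\Hom_{\cV(\Lambda)}(v,\cF_{w'}X\cE_wv).
\]
This functor takes values in free $B'$-modules. It is equivariant for $H$ and for the stabilizer of $\nu'$. The only ordered monomial from $-\Lambda$ to $-\Lambda$ which survives in $\cV(\Lambda)$ is $v$. So by Proposition \ref{rank1}, every $\Psi(X)$ lies in the thick subcategory generated by $B'$.

If $\Psi(X'X'')\ne0$, then $-w\Lambda+\mathrm{wt}X''$ is a weight of the module. Thus $w^{-1}\mathrm{wt}X''$ is a nonnegative sum of simple roots, and $\vartheta_k(X')\le0$. Hence $\Psi$ factors through $\cA_k(\nu')$.

The graded rank of $\Psi(X)$ is the matrix coefficient of $X$ between the two extremal vectors. Lusztig's element $T_w(\prod_jE_j^{(m_j)})$ lies in the integral positive half for $I$, and takes one extremal vector to a unit multiple of the other \cite[37.1.2, 41.1.3]{Lu}. So these ranks generate the unit ideal of $\Z[q^{\pm1}]$. All of them are multiples of the rank of $\Psi(X_0)$, which is therefore one. We obtain an equivariant homomorphism $B\to B'$, and $X_0\cE_wv\cong\cE_{w'}v$ after forgetting $H$.

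We show that $B\to B'$ is finite. Let $z$ be a closed point of $\operatorname{Spec}B'$ other than the origin. For an indecomposable object of extremal weight $\mu$, let $b_i(y)=y^{-\mu_i}+\cdots$ be the generating series of clockwise $i$-bubbles on its left, evaluated at $z$. On $v$ these series are monic polynomials, whose coefficients are the coordinates of $z$. By the bubble slide relations \cite{KL3,BD}, an upward strand of colour $j$ with dot $x$ multiplies $b_i$ by $(y-x)^{-2}$ if $i=j$, and by $\pm Q_{ij}(y,x)$ otherwise.

For $a\in\kk$, define a weight $\mu^a$ by letting $-\mu^a_i$ be the order of vanishing of $b_i$ at $y=a^{d_i}$. By our choice of $Q_{ij}$, a strand of colour $j$ adds $\alpha_j$ to $\mu^a$ if its dot has eigenvalue $a^{d_j}$, and otherwise leaves $\mu^a$ unchanged. On $v$ we have $\mu^a=-\Lambda^a$, where the $\Lambda^a$ are dominant and sum to $\Lambda$.

At an extremal step we apply $\cE_j^{(n)}$ to an object killed by $\cF_j$. There $b_j$ is a polynomial of degree $n$, and the cyclotomic nilHecke relation gives $b_j(y)=\prod(y-x_s)$, the product being over the $n$ new dots. So the step replaces $\mu^a$ by $s_j\mu^a$. It follows that the strands of $X_0$ whose dots have eigenvalue $a^{d_j}$ have total weight
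\[
w\Lambda^a-w'\Lambda^a=\sum_{j\in\bj_k}\Lambda^a_j\,w\alpha_j .
\]
This is nonzero for some $a\ne0$. So some symmetric polynomial of positive degree in the dots of $X_0$ does not vanish at $z$. Thus only the origin lies over the origin of $\operatorname{Spec}B$, and the graded homomorphism $B\to B'$ is finite.

Both rings are polynomial rings of the same Krull dimension, so the homomorphism is injective. Comparing graded dimensions, it is bijective. Hence $B$ is admissible and $\Psi$ is fully faithful.

Finally, the dual $\Psi(X_0)^\vee$ also lies in the thick subcategory generated by $B'$. Tensoring with $\Psi(X_0)$ shows that $B'$ lies in the thick subcategory generated by $\Psi(X_0)$. So every $\Psi(X)$ does too.
\end{proof}

\subsection{Two obstructions}

The last result explains the shape of the construction. It concerns any attempt to make a power of $\cE_i$ vanish, as in Theorem \ref{main}(iii), by means of a cocommutative Hopf algebra.

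\begin{prop}\label{nogo}
Let $\mathsf H$ be a finite dimensional, connected, nonnegatively graded, cocommutative Hopf algebra over $\kk$, acting monoidally on the thick quiver Hecke category of a Cartan datum. Let $i\cdot i=2$. Suppose that $M=\Hom(\cE_i^{(n)},\cE_i^n)$ is free over a graded subalgebra $\mathsf H_1\ne\kk$, of graded dimension $h(q)$.
\begin{enumerate}
\item[(i)] If $h(\zeta)=0$, then the order of $\zeta^2$ is a power of $p$.
\item[(ii)] There is no $j$ with $Q_{ij}(x,y)=x^d-y$, up to nonzero coefficients, where $d>1$ is prime to $p$.
\end{enumerate}
\end{prop}

\begin{proof}
The dual of $\mathsf H$ is the coordinate ring of an infinitesimal group scheme $G$, so $x^{p^s}$ is invariant for large $s$. The module $M$ is free of rank one over $\kk[x_1,\dots,x_n]$. Hence $M/\mathsf H_1^{>0}M$ is finitely generated over $\kk[x_1^{p^s},\dots,x_n^{p^s}]$. Its graded dimension, a shift of $(1-q^2)^{-n}h(q)^{-1}$, can therefore have poles only where $q^{2p^s}=1$. This proves (i).

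Suppose that $j$ exists. The action multiplies the mixed crossings by polynomials, so it preserves the ideal $(x^d-y)$. Then $g(x)^d$ is a polynomial in $x^d$. Write $g(x)=x(1+\sum_{k\ge1}a_kx^k)$, with the $a_k$ nilpotent. Extracting a $d$th root shows that $a_k=0$ unless $d\mid k$. The kernel of the action of $G$ on $\kk[x]$ acts on $M$ by unipotent $\kk[x_1,\dots,x_n]$-linear operators, hence trivially. So $\mathsf H$ acts on $M$ through a quotient concentrated in degrees divisible by $2d$. As $\mathsf H_1$ acts faithfully, $h$ is a nonconstant polynomial in $q^{2d}$. This contradicts (i).
\end{proof}

\end{document}
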